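\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}\newcommand{\rb}{\overline\rho}\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varpi}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sel}{Sel}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Ordinary lifts over finite rings]{Congruences between Hilbert modular forms: ordinary lifts over finite rings}
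\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $l$ any prime. Let $\rho$ be an odd two-dimensional representation of $G_F$ over a finite local $\Z_l$-algebra, whose residual representation is modular or reducible. We prove that over a solvable totally real extension, $\rho$ arises from the ordinary Hecke algebra of parallel weight two and level one. We also construct ordinary modular lifts of $\rho$ with a prescribed ring of coefficients, so that every Hilbert eigenform becomes congruent to an ordinary one modulo any given power of $l$. No hypothesis is made on the image. Over $F$ itself we prove a local-global principle under a mild hypothesis, and show that some hypothesis is needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
\subsection{}
A Hilbert eigenform which is not ordinary at a prime $l$ may still be congruent to one which is. Barnet-Lamb, Gee and Geraghty \cite{BLGG} showed that this is the rule. Let $F$ be totally real, and let $\rb:G_F\to\GL_2(\overline\F_l)$ be modular and irreducible on $G_{F(\zeta_l)}$, with $l\ge7$ and $[F(\zeta_l):F]>4$. They proved that over a solvable extension, $\rb$ comes from an ordinary form of parallel weight two and level one. They deduced that $\rb$ has an ordinary modular lift over $F$ if it is reducible at the places above $l$. The sequel \cite{BLGG2} treats all odd $l$, still assuming irreducibility on $G_{F(\zeta_l)}$, and excluding two projective images when $l=5$.

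These results concern congruences modulo a maximal ideal. We show that the same phenomenon occurs to every depth. Let $B$ be any finite local $\Z_l$-algebra and let $\rho:G_F\to\GL_2(B)$ be odd, with $\rb$ modular or reducible. The prime $l$ and the image of $\rho$ are arbitrary.
\begin{itemize}
\item Over a solvable extension, the traces of $\rho$ are given by a homomorphism to $B$ from the ordinary cuspidal Hecke algebra of parallel weight two and level one (Theorem \ref{levelone}).
\item Write $B$ in any way as a quotient of a reduced finite flat local $\Z_l$-algebra $A$. Over a solvable extension, $\rho$ has an ordinary modular lift to $\GL_2(A)$, subject when $l=2$ to an obviously necessary condition at infinity (Theorem \ref{strong}). Thus every Hilbert eigenform becomes congruent modulo $l^n$ to a single ordinary newform of weight two.
\item Suppose that $\ad\rb$ and $\ad\rb(1)$ have no common constituent over $\F_l$. Then $\rho$ has an ordinary modular lift to $\GL_2(A)$ over $F$ itself if and only if the corresponding local lifts exist (Theorem \ref{overF}). For $l$ odd and $\rb$ irreducible, the hypothesis holds unless $\rb$ is dihedral and $[F(\zeta_l):F]=2$.
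\end{itemize}
One would like to drop the hypothesis in the third statement, but this is impossible for every $l$ (Proposition \ref{counter}). We do not determine exactly when the local-global principle holds. We also do not know whether the single newform in the second statement can be given level one.

Lifts of representations modulo prime powers have been constructed by Camporino--Pacetti \cite{CP}, Khare--Ramakrishna \cite{KR} and Nikoloski--Patrikis \cite{NP}, under hypotheses on $l$ and $\rb$. For the rings $\OO/\vp^n$, and under Taylor--Wiles hypotheses, these works and the known modularity lifting theorems already give much of the third statement.

Here is the argument in outline. An extension of degree $l$ multiplies the global obstruction to a lifting problem by $l$, and so kills it. We can therefore solve any finite lifting problem, with prescribed local behaviour, over a solvable extension. Once a sufficiently deep lift has been found, the method of Ramakrishna \cite{Ram}, in the relative form due to Fakhruddin--Khare--Patrikis \cite{FKP}, gives a lift to characteristic zero.

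To prove modularity we apply the same idea to a family. We join $\rho$ to a modular representation by an approximate family over an integral base, and improve the approximation indefinitely using a bounded number of Taylor--Wiles primes. The adjoint Selmer group of the modular member vanishes, by a theorem of Newton--Thorne \cite{NT}. A Fitting ideal then provides a Hecke operator which spreads the eigenform over the whole family. Related ideas appear in Thorne's modularity theorem for close approximations \cite{Tho}, and in the tame Skinner--Wiles method of Dotto--Thorne \cite{DT}. The latter paper proves ordinary modularity theorems for $l$ odd and $\rb$ reducible, under a condition on the ratio of the two characters whose removal is announced there. We do not use the results of these two papers.

It remains to find one ordinary form from which to start. In place of the rank four unitary groups of \cite{BLGG}, we move a supercuspidal form along a family until it is too ramified, modulo a small power of $l$, to come from forms with potentially good reduction over a tame extension.

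Section \ref{sec:finite} contains two general lifting lemmas, which we use in section \ref{sec:zero} to construct lifts to characteristic zero. The families are built in section \ref{sec:family}, and the starting forms in section \ref{sec:seeds}. The main theorems are in section \ref{sec:main}.

\subsection{Notation}\label{notation}
We write $E$ for a finite extension of $\Q_l$, with ring of integers $\OO$, uniformiser $\vp$ and residue field $k$. The cyclotomic character is $\eps$, with reduction $\omega$. We put $\g=\mathfrak{sl}_2$, $e=\mat0100$ and $e'=\mat0010$. A star denotes the Cartier dual. Representations are continuous.

The fields $F$ and $L$ are totally real. A \emph{solvable extension} is a tower of cyclic extensions of totally real fields. Such extensions exist with prescribed completions at finitely many finite places, linearly disjoint from any given finite extension \cite[Lemma 4.1.2]{CHT}. The letter $S$ denotes a finite set of places containing those above $l$ and $\infty$, and also the set of places above these in an extension. A decomposition group is written $G_v$. For finite $v\nmid l$ we write $q_v$, $\sigma_v$, $\tau_v$ for the norm, an arithmetic Frobenius lift and a generator of tame inertia.

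A \emph{coefficient ring} is a complete Noetherian local $\Z_l$-algebra with finite residue field. An \emph{order} is a coefficient ring which is reduced, finite and flat over $\Z_l$. A \emph{specialisation} is the composite with a homomorphism to $\overline\Z_l$. A representation is \emph{odd} if complex conjugations have characteristic polynomial $X^2-1$. It is \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. Reducibility of residual representations is always meant over $\overline\F_l$.

For $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_2$ over $F$, we normalise $\rho_\pi$ dually to \cite{BLGG}. A \emph{form} will mean such a $\pi$ of parallel weight two and trivial central character. For a form, $\det\rho_\pi=\eps$ and $\tr\rho_\pi(\sigma_v)$ is the eigenvalue of $T_v$. If $\pi$ is not CM then $\rho_\pi$ is strongly irreducible. We use local-global compatibility, and solvable base change and descent, without comment.

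For $v\mid l$, a representation of $G_v$ has \emph{weight two} if it is de Rham with the labelled Hodge--Tate weights of $\eps\oplus1$. A local representation is \emph{special} if its monodromy operator is non-zero. If it is not special, then it is potentially unramified (for $v\nmid l$), or potentially Barsotti--Tate and either ordinary or non-ordinary (for $v\mid l$ and weight two). We call this alternative its \emph{kind}. Special representations of weight two are also ordinary.

We need two facts about local lifting rings with fixed determinant.
\begin{itemize}
\item[(R1)] A potentially Barsotti--Tate lifting ring of given inertial type has formally smooth generic fibre of dimension $3+[F_v:\Q_l]$ \cite[Theorem 3.3.8]{Kpst}. The kind is constant on its components.
\item[(R2)] Suppose that $\omega|_{G_v}=1$. Consider the lifts of the trivial representation, of determinant $\eps$, in one of the following classes: unramified (for $v\nmid l$), extensions of $1$ by $\eps$, ordinary Barsotti--Tate, non-ordinary Barsotti--Tate. If the class is non-empty, it is the set of points of an $\OO$-flat domain with regular generic fibre. The same is true of the odd lifts of any odd residual representation at a real place. See \cite[\S\S2.5--2.6]{Kff}, \cite[Proposition 2.3]{Gee}, \cite[\S\S2.3--2.5]{K2} and \cite[\S3]{KW}.
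\end{itemize}
Domains as in (R2) which have an $\OO$-point are geometrically integral, so their completed tensor products are again domains with regular generic fibre.

\section{Two lifting lemmas.}\label{sec:finite}
\subsection{Killing obstructions by base change}
All lifts in this section have a fixed determinant. For a discrete $l$-power torsion $G_{F,S}$-module $W$, let $H^2_c(W)$ be the second cohomology of the mapping fibre of $C^\bullet(G_{F,S},W)\to\bigoplus_{v\in S}C^\bullet(G_v,W)$. By Poitou--Tate duality it is dual to $H^1(G_{F,S},W^*)$.

Let $B'\to B$ be a surjection with square zero kernel $\mathfrak a$, and put $W=\g\otimes\mathfrak a$. Suppose given $\rho:G_{F,S}\to\GL_2(B)$ and lifts $r_v$ to $B'$ for $v\in S$. Choose a set-theoretic lift of $\rho$. Its failure to be multiplicative and its differences from the $r_v$ define an \emph{obstruction class} $o\in H^2_c(W)$. Given groups $Z_v\subset Z^1(G_v,W)$, the \emph{dual Selmer group} consists of the classes in $H^1(G_{F,S},W^*)$ orthogonal to every $Z_v$. The class $o$ is orthogonal to it if and only if $\rho$ has a lift whose restriction to each $G_v$ is $(1+W)$-conjugate to $(1+z_v)r_v$ for some $z_v\in Z_v$.

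An \emph{$S$-tower} is a tower $L/F$ of cyclic extensions of degree $l$ such that $G_L\to G_{F,S}$ is surjective.

\begin{lem}\label{tower}
Let $B'\to B$ be a surjection of coefficient rings with finite kernel. Let $\rho:G_{F,S}\to\GL_2(B)$ have local lifts $r_v$ to $B'$ for $v\in S$. Then there are an $S$-tower $L/F$ and a lift $G_{L,S}\to\GL_2(B')$ which, at each place above $v\in S$, is conjugate to $r_v$ by a matrix trivial in $B$. Each finite place of $S$ may be required either to split completely or to be inert in $L$.
\end{lem}
\begin{proof}
By induction we may assume that the kernel is killed by $\m_{B'}$. Let $K$ be the field cut out by $\rb$ and $\omega$. Choose $F_1/F$ cyclic of degree $l$, ramified at some place outside $S$, and with the required behaviour at $S$. A class inflated from $H^1(KF_1/F_1,W^*)$ is the restriction of a class $\phi$ over $F$. Its pairing with the obstruction class over $F_1$ is therefore $l\langle o,\phi\rangle=0$.

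By the Chebotarev density theorem there is a non-empty finite set $T$ of places of $F_1$, outside $S$ and split in $KF_1$, such that every class in $H^1(G_{F_1,S},W^*)$ vanishing at $T$ is inflated. Taking $Z_v=0$ on $S$, and all cocycles on $T$, we obtain a lift over $F_1$ unramified outside $S\cup T$. Inertia at $T$ acts through groups of order dividing $l$. A further cyclic extension of degree $l$, ramified at $T$ and with the required behaviour at $S$, removes this ramification.
\end{proof}

\subsection{Successive approximation}
Let $\Lambda$ be a coefficient ring which is flat over $\OO$. We give it the $\vp$-adic topology, and fix an ideal $I$. Fix $1\le M\le m_0$ and $m_0+M\le N\le\infty$. Let $\rho:G_{F,S}\to\GL_2(\Lambda/\vp^{m_0+M}I)$ be a representation, and put $W=\g\otimes I/\vp^MI$.

A \emph{local condition} at $v$ consists of a group $Z_v\subset Z^1(G_v,W)$ and a set $\mathcal C_v$ of representations $G_v\to\GL_2(\Lambda/\vp^{N+M}I)$ congruent to $\rho$ modulo $\vp^M$. We require that for $r\in\mathcal C_v$, $z\in Z_v$ and $m_0\le m\le N-M$, some member of $\mathcal C_v$ is congruent to $(1+\vp^mz)r$ modulo $\vp^{m+M}I$. If $N=\infty$ we also require $\mathcal C_v$ to be compact. A representation \emph{satisfies} the condition if on $G_v$ it is conjugate, by a matrix trivial modulo $\vp^{m_0}I$, to the reduction of a member of $\mathcal C_v$. The next lemma is modelled on \cite{FKP}.

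\begin{lem}\label{newton}
Suppose that $\rho$ satisfies local conditions at the places of $S$ whose dual Selmer group is killed by $\vp^{M-1}$. Then $\rho\bmod\vp^{m_0}I$ has a lift to $\Lambda/\vp^NI$ which satisfies them.
\end{lem}
\begin{proof}
Suppose inductively that $\rho$ is defined modulo $\vp^{m+M-1}I$, where $m_0\le m\le N-M$, and choose local lifts conjugate to members of the $\mathcal C_v$. Let $o\in H^2_c(W)$ be the obstruction class for lifting $\rho$ to $\Lambda/\vp^{m+2M-1}I$. Computing with the same set-theoretic lift, we see that the class for lifting $\rho\bmod\vp^mI$ to $\Lambda/\vp^{m+M}I$ is $\vp^{M-1}o$. This is orthogonal to the dual Selmer group. So $\rho\bmod\vp^mI$ has a lift modulo $\vp^{m+M}I$ satisfying the conditions. If $N=\infty$, the resulting sequence converges.
\end{proof}

\section{Lifting to characteristic zero.}\label{sec:zero}
\subsection{Auxiliary Steinberg places}
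In this section all determinants equal a totally odd character $\psi$ with $\psi/\eps$ of finite order. Put $d_v=[F_v:\Q_l]$ for $v\mid l$, $d_v=-1$ for $v\mid\infty$, and $d_v=0$ otherwise. Thus $\sum_vd_v=0$.

Consider a representation $r(x):G_v\to\GL_2(\OO[[x_1,\dots,x_{3+d_v}]])$. Its differential at $0$ is a map $\OO^{3+d_v}\to Z^1(G_v,\g_\OO)$, and we let $Z_v$ be the saturation of the image. We call $r(x)$ a \emph{chart}, with centre $r(0)$, if the differential is injective and $Z_v$ contains the coboundaries. The chart has \emph{depth at most $b$} if the image contains $\vp^bZ_v$. In that case Taylor expansion shows that the $r(x)$ with $x\equiv0\pmod{\vp^{M+b}}$, together with $Z_v/\vp^M$, form a local condition for $\Lambda=I=\OO$, $m_0=M+2b$ and $N=\infty$.

An odd representation at a real place is the centre of a chart. So is a representation of weight two at $v\mid l$: we use (R1) or, in the special case, the space of extensions of its two characters. For finite $v\nmid l$, a representation $r$ is the centre of a chart if $H^2(G_v,\ad^0r)[1/l]=0$. This fails only if $r[1/l]$ is a twist of $\eps\oplus1$. It can then be repaired by an arbitrarily small perturbation, twisting the two summands by mutually inverse unramified characters. We rescale these charts so that the inertial type and the kind are constant on them.

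Let $w\nmid l$ be a place with $\psi|_{G_w}=\eps$. We say that a representation of $G_w$ is \emph{Steinberg} if it is conjugate to one of the form
\[\sigma_w\mapsto\mat{q_w}a01,\qquad\tau_w\mapsto\mat1{a'}01 .\]
Over $\OO$, we may vary $a$ and $a'$ and conjugate by $1+xe'$. This gives a chart of depth at most $b$ whenever $\vp^b\in(q_w-1,a)$.

Fix $n\ge1$, and let $\Gamma(n)$ be the kernel of $\SL_2(\OO)\to\SL_2(\OO/\vp^n)$. A representation $\rho$ over $\OO$ or $\OO/\vp^N$ is \emph{large} if $\rho(\ker\eps\cap\ker\psi)$ contains the image of $\Gamma(n)$. The Frattini subgroup of $\Gamma(n)$ contains some $\Gamma(n_1)$, so largeness can be checked modulo $\vp^{n_1}$. Suppose that there is an element $g_0\in G_F$ with
\begin{equation}\label{g0}
\rho(g_0)\equiv1\pmod{\vp^n},\qquad\psi(g_0)=\eps(g_0),\qquad(\eps(g_0)-1)\mid\vp^b .
\end{equation}
If $\rho$ is large, we can then modify $g_0$ to make $\rho(g_0)$ any given conjugate of $\diag(\eps(g_0),1)$.

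\begin{prop}\label{zero}
There is an integer $N$, depending only on $\OO$, $n$ and $b$, with the following property. Let $\rho:G_{F,S}\to\GL_2(\OO/\vp^N)$ be large, with an element $g_0$ as in \eqref{g0}. Suppose that for each $v\in S$ it lifts to the centre of a chart of depth at most $b$. Then $\rho\bmod\vp^n$ has a large, finitely ramified lift to $\OO$ which at each $v\in S$ is conjugate to a point of the chart.
\end{prop}
\begin{proof}
Constants written $O(1)$ depend only on $\OO$ and $n$. We take $M\ge n_1$ large compared with them, and $N=2M+2b$. Let $\Sel_j$ and $\Sel_j^*$ be the Selmer and dual Selmer groups of $W_j=\g/\vp^j$ defined by the $Z_v$, and write $\ell$ for length. The \emph{exponent} of a module is the least $a$ such that $\vp^a$ kills it. If $\Sel_M^*$ has exponent less than $M$, we are done by Lemma \ref{newton}. Otherwise we will add a place to $S$, with a chart of depth at most $b$, so that $\ell(\Sel_M)$ decreases. This suffices.

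\medskip{\sl Step 1: A Selmer class of large order.}
The invariants of $W_j$ and $W_j^*$ have length $O(1)$, so Wiles's formula gives $\ell(\Sel_j)=\ell(\Sel_j^*)+O(1)$. Let $a$ be the exponent of $\Sel_M$. As the $Z_v$ are saturated, the sequence $0\to W_a\to W_M\to W_{M-a}\to0$ gives $\ell(\Sel_M)\le\ell(\Sel_a)+O(1)$. The map $\Sel_a^*\to\Sel_M^*[\vp^a]$ has kernel of length $O(1)$, so $\ell(\Sel_M^*)\ge\ell(\Sel_a^*)+M-a-O(1)$. Hence $a\ge M-O(1)$. Choose cocycles $x$ and $\phi$ representing classes of maximal order in $\Sel_M$ and $\Sel^*_M$.

\medskip{\sl Step 2: The new place.}
Let $\Omega$ be the field cut out by $\rho$, $\psi/\eps$ and $\mu_{l^N}$. The group $\Gal(\Omega/F)$ has $\Gamma(n)/\Gamma(N)$ as a normal subgroup. Since $H^0(\Gamma(n),\g_E)=H^1(\Gamma(n),\g_E)=0$, the groups $H^1(\Omega/F,W_M)$ and $H^1(\Omega/F,W_M^*)$ have exponent $O(1)$. The $\OO$-spans of $x(G_\Omega)$ and $\phi(G_\Omega)$ are stable under $\Gamma(n)$, so they contain $\vp^{O(1)}W_M$ and $\vp^{O(1)}W_M^*$.

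Arrange that $\rho(g_0)=\diag(\eps(g_0),1)$. A group is not the union of two cosets of subgroups of index at least $3$. So there is $g\in G_\Omega g_0$ such that the diagonal part of $x(g)$ and the functional $\phi(g)|_{\OO e}$ each generate a module of length at least $M-O(1)$. Choose $w\notin S$ with $\sigma_w$ close to $g$, and take the Steinberg chart with $a=a'=0$. Its cocycles are those with $z(\sigma_w)\in\OO e+\OO e'$ and $z(\tau_w)\in\OO e$.

Let $C$ be the intersection of the old and new Selmer groups. The class $x$ shows that $C$ has colength at least $M-O(1)$ in the old group. For $z$ in the new group, reciprocity shows that $\phi(\sigma_w)$ kills $\OO z(\tau_w)$. So $C$ has colength $O(1)$ in the new group, and the length has decreased.
\end{proof}

\subsection{Avoiding base change}
Consider the following hypothesis on an odd $\rb$.
\begin{itemize}
\item[(H)] The $\F_l[G_F]$-modules $\ad\rb$ and $\ad\rb(1)$ have no common Jordan--H\"older factor.
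\end{itemize}
It forces $l$ to be odd. It holds if $\zeta_l\notin F(\ad\rb)$. It also holds if $l$ is odd and $\ad^0\rb$ is absolutely irreducible, as one sees from the determinant of complex conjugation on each factor. So for $l$ odd and $\rb$ irreducible, it can fail only if $\rb$ is dihedral and $[F(\zeta_l):F]=2$. The next proof uses the doubling method of Khare--Larsen--Ramakrishna \cite{KLR}, together with a pigeonhole argument going back to Neukirch.

\begin{lem}\label{double}
Assume \textup{(H)}. Let $B'\to B$ be a surjection of finite quotients of an order $A$. Let $\rho:G_{F,S}\to\GL_2(B)$ have local lifts $r_v$ to $A$ for $v\in S$. Then $\rho$ has a lift $G_F\to\GL_2(B')$ which at each $v\in S$ is conjugate to $r_v$ by a matrix trivial in $B$, and which has Steinberg lifts to $A$ at its other ramified places.

If $A=\OO$, if $\rho$ is large and defined at least modulo $\vp^{n_1}$, and if \eqref{g0} holds, then these Steinberg lifts may be taken to have depth at most $b$.
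\end{lem}
\begin{proof}
We may assume that the kernel has length one. Put $W=\ad^0\rb$, and let $K$ be the field cut out by $\rb$ and $\omega$. We call a class \emph{inflated} if it comes from $\Gal(K/F)$. Below, $\Omega$ denotes an extension of $K$ cut out by lifts of $\rb$, cocycles valued in $W$, $\psi/\eps$, and $\mu_{l^j}$ for some large $j$. The chief factors of $\Gal(\Omega/K)$ occur in $\ad\rb$. So by (H), for any $\F_l[G_F]$-submodule $U\subset W$, a class in $H^1(F,U^*)$ which vanishes on $G_\Omega$ is inflated.

\medskip{\sl Step 1: Inflated classes.}
The group $H^1(K/F,W^*)$ vanishes if $\zeta_l\notin F(\ad\rb)$. By (H), it also vanishes if the projective image of $\rb$ has a normal Sylow $l$-subgroup. In the remaining cases the projective image has a cyclic quotient of even order, so it is $\PGL_2(k')$ for a finite field $k'$, by Dickson's theorem. The group then vanishes unless $k'=\F_5$ \cite[Lemma 2.48]{DDT}.

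Suppose that $k'=\F_5$. Choose $t\in\rho(G_F)$ of order prime to $5$ with projective reduction $\diag(2,1)$. Let $C$ be a minimal $t$-stable $5$-subgroup of $\rho([G_F,G_F])$ which reduces onto the upper unipotent group. The action of $t$ on the Frattini quotient of $C$ is diagonalisable over $\F_5$, so $C$ is cyclic. A generator $g$ is conjugate to $g^a$ with $a\equiv2\pmod5$. Now $\tr g^a-2\in(\tr g-2)(a^2+\m_B)$, so $\tr g=2$ and $g$ is conjugate to $1+e$.

Add to $S$ a place $w_0$ with Frobenius $g$, and choose a Steinberg lift there with $a=1$. A non-zero inflated class is non-zero on a Sylow $5$-subgroup. It therefore pairs non-trivially with some cocycle obtained by varying $a'$.

\medskip{\sl Step 2: Reduction to one nilpotent element.}
Let $X\in W$ be a non-zero nilpotent, and write $X=\gamma e\gamma^{-1}$ with $\gamma\in\GL_2(A)$. For $\rho$, or for any lift of it, we let $g_X\in G_K$ be an element acting by $\gamma\diag(\eps(g_X),1)\gamma^{-1}$. We take $g_X=1$ for the first assertion of the lemma, and $g_X$ as in \eqref{g0} for the second. Places with Frobenius in $G_\Omega g_X$ carry Steinberg lifts of the required sort, and they detect every class which is not inflated. Add enough of them to $S$ that for every $U$, the classes in $H^1(G_{F,S},U^*)$ vanishing at all places of $S$ are inflated.

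For $U=W$ there are now no such non-zero classes, so $\rho$ has a lift $\rho'$ to $B'$. Let $z\in\bigoplus_SH^1(G_v,W)$ be its difference from the $r_v$. After varying $a'$ at $w_0$ if necessary, $z$ is orthogonal to the inflated classes. The nilpotents span $W$. So pairing with $z$ is a sum of functionals $\phi\mapsto\langle X,\phi(g)\rangle$, with $X$ nilpotent and $g\in G_K$. Each of these is given by an element of $\bigoplus_SH^1(G_v,U)$, where $U=\F_l[G_F]X$, and $z$ differs from the sum of these elements by a global class.

We treat the summands one at a time, extending the remaining ones by zero whenever $S$ grows. We may thus assume that $z$ is valued in $U=\F_l[G_F]X$ and is orthogonal to the inflated classes of $U^*$.

\medskip{\sl Step 3: Doubling.}
We construct places $w_1,w_2,\dots$ with Frobenius in $G_\Omega g_X$, and classes $h_j\in H^1(G_{F,S\cup\{w_j\}},U)$ with $h_j|_S=z$ and $h_j(\tau_{w_j})\in\F_l^\times X$. Writing $s_i=h_i(\sigma_{w_i})$, we require
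\[h_i(\sigma_{w_j})=h_j(\sigma_{w_i})=-s_i\qquad(i<j).\]
Suppose this done for $i<j$. Each $h_i$ is ramified at a place where the others are not. So there is $g\in G_\Omega g_X$ with $h_i(g)=-s_i$ for all $i<j$. Let $\Omega'$ be obtained from $\Omega$ by adjoining the splitting fields of these $h_i$. Extend $z$ to $S'=S\cup\{w_i:i<j\}$ by the unramified classes $\sigma_{w_i}\mapsto-s_i$.

As $X$ generates $U$, the functionals $\langle X,\phi(g')\rangle$ with $g'\in G_{\Omega'}$ are exactly the functionals on $H^1(G_{F,S'},U^*)$ which kill the inflated classes. After changing $g$ by an element of $G_{\Omega'}$, we therefore have $\langle X,\phi(g)\rangle=\langle z,\phi\rangle$ for all $\phi$. Choose $\sigma_{w_j}$ close to $g$. Poitou--Tate duality now provides $h_j$.

There are $i<j$ with $s_i=s_j$. The class $h=(h_i+h_j)/2$ restricts to $z$ on $S$ and vanishes on $\sigma_{w_i}$ and $\sigma_{w_j}$. So $(1+h)\rho'$ has Steinberg lifts at $w_i$ and $w_j$, as required.
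\end{proof}

\subsection{A lifting theorem}
\begin{thm}\label{lift}
Let $B$ be a finite quotient of an order $A$, and let $\psi:G_{F,S}\to A^\times$ be as above. Let $\rho:G_{F,S}\to\GL_2(B)$ have local lifts $r_v$ to $A$ for $v\in S$, whose specialisations have weight two if $v\mid l$. Then there are an $S$-tower $L/F$, split at $S$, and a finitely ramified lift $G_L\to\GL_2(A)$, each specialisation of which has the following properties.
\begin{enumerate}
\item It is strongly irreducible, and special at some place not dividing $l$.
\item Above each finite $v\in S$ it has the kind and inertial type of the corresponding specialisation of $r_v$. In the potentially Barsotti--Tate case it lies on the same component.
\end{enumerate}
If $A=\OO$ and $B=\OO/\vp^n$, the image contains $\Gamma(n)$. If \textup{(H)} holds, we may take $L=F$.
\end{thm}
\begin{proof}
Let $\prod\OO_i$ be the normalisation of $A$. Choose $n$ such that the ideal $\mathfrak f=\prod\vp_i^n\OO_i$ lies in $\ker(A\to B)$. By Lemma \ref{tower} or Lemma \ref{double} we may assume that $B=A/\mathfrak f$. To lift to $A$ is then to lift from $\OO_i/\vp_i^n$ to $\OO_i$ for each $i$. So we may assume that $A=\OO$ and $B=\OO/\vp^n$.

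The group $\Gamma(n)$ is topologically generated by finitely many non-trivial unipotent elements. For each of them, add to $S$ a place at which $\rho$ and $\psi/\eps$ are trivial, with a Steinberg lift sending $\tau_w$ to that element. Any $\Gamma(n)$-conjugates of the generators still generate, so every lift with this local behaviour is large.

Perturb the $r_v$ if necessary, and choose charts centred at them. Choose $b$ and $g_0$ such that the charts have depth at most $b$ and \eqref{g0} holds. Let $N$ be given by Proposition \ref{zero}. Lift $\rho$ modulo $\vp^N$ by Lemma \ref{tower}, and apply the proposition.

Under (H), first lift modulo $\vp^{n_1}$ by Lemma \ref{double}, and add the new places to $S$. Then choose the charts, $b$ and $N$, and lift modulo $\vp^N$ by the second assertion of that lemma.
\end{proof}

\section{Continuing an eigenform along a family.}\label{sec:family}
\subsection{Quaternionic forms}\label{quat}
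Let $D/F$ be a totally definite quaternion algebra. Let $U=\prod U_v$ be an open subgroup of $(D\otimes\mathbb A^\infty)^\times$ which contains the centre and is compact modulo it. Unless otherwise stated, $U_v=F_v^\times\OO_{D_v}^\times$; we then say that $U_v$ is \emph{maximal}. Let $\chi=\prod\chi_v$ be a character of $U$ of finite order, trivial on the centre and on every maximal $U_v$.

Let $\mathcal S(U,\chi)$ be the module of functions $f:D^\times\backslash(D\otimes\mathbb A^\infty)^\times\to\OO$ with $f(gu)=\chi(u)f(g)$. The $T_v$ at the good places generate a reduced $\OO$-algebra $\T(U,\chi)$. It carries a pseudorepresentation $t$ of $G_F$, of determinant $\eps$, with $t(\sigma_v)=T_v$. The \emph{stabilisers} are the finite groups $(g^{-1}D^\times g\cap U)/F^\times$. The orders of their elements are bounded in terms of the roots of unity $\zeta$ with $\zeta+\zeta^{-1}\in F$. If $\chi^{l^a}=1$ and $\chi$ is trivial on the stabilisers, then
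\begin{equation}\label{cong}
\mathcal S(U,\chi)/(\zeta_{l^a}-1)=\mathcal S(U,1)/(\zeta_{l^a}-1).
\end{equation}

Let $Q$ be a finite set of good places with $q_v\equiv1\pmod{l^N}$, where $N$ is large compared with an integer $j$. Let $U_0(Q)$ have Iwahori level at $Q$. Let $\Delta_v$ be the quotient of order $l^j$ of the multiplicative group of the residue field. Let $U_j(Q)$ be the kernel of the map $U_0(Q)\to\Delta=\prod_Q\Delta_v$ given by the ratio of the diagonal entries. The stabilisers map trivially to $\Delta$. So $\mathcal S(U_j(Q),\chi)$ is free over $\OO[\Delta]$, with coinvariants $\mathcal S(U_0(Q),\chi)$.

Let $\T'$ be generated by $\T(U_j(Q),\chi)$ and the double coset operators of $\diag(a,1)$, for $v\in Q$ and $0\ne a\in\OO_{F_v}$. By local class field theory these operators define characters $\xi_v:G_v\to\T'^\times$, which on inertia give the action of $\Delta_v$. We have $t|_{G_v}=\xi_v+\eps\xi_v^{-1}$.

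Let $\T^{\rm ps}$ be the quotient of $\T(U_j(Q),\chi)$ acting on the infinite-dimensional automorphic representations which are principal series at every place of $Q$. If $Q$ is non-empty, all the other representations are killed by
\[\theta=\prod_{v\in Q}\bigl(t(\sigma_v)^2-(1+q_v)^2\bigr).\]
This use of $\theta$ follows Pan \cite{Pan}.

\subsection{The continuation argument}
Let $P$ be a coefficient ring over $\OO$ with residue field $k$, which is an $\OO$-flat domain with $P[1/l]$ regular. Let $I_0$ be an ideal such that $P/I_0$ is finite over $\OO$ and $(P/I_0)[1/l]=E^r$ for some $r\ge1$. Write $x_1,\dots,x_r:P\to\OO$ for the corresponding points. Suppose given $\rho_0:G_{F,S}\to\GL_2(P/I_0)$ and local lifts $r_v$ to $P$ for $v\in S$, all of determinant $\eps$. We assume the following.
\begin{itemize}
\item Each $\rho_i=x_i\circ\rho_0$ is strongly irreducible, and $\rho_1=\rho_\pi$ for a form $\pi$.
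\item For $v\mid l$, the specialisations of $r_v$ have weight two, and are all semistable over one finite extension of $F_v$.
\end{itemize}

\begin{prop}\label{cont}
Every $\rho_i$ is modular. Moreover, let $J\subset P$ be an open ideal. Then there are an $S$-tower $L/F$, split or inert at each finite place of $S$ as we choose, and a representation $\rho':G_L\to\GL_2(P/J)$, congruent to $\rho_0$ modulo $I_0+J$ and conjugate to $r_v$ above each $v\in S$, with the following property.

Suppose that $\pi_L$ contributes to $\mathcal S(U,\chi)$, with $D$ split and $U$ maximal outside $S$. Then for suitable $Q$ and $j$:
\begin{enumerate}
\item There is a homomorphism $\T^{\rm ps}\to P/J$ sending $t$ to $\tr\rho'$. If $D$ is split, $U$ is maximal and $\pi$ is ordinary at the places above $l$, it factors through the ordinary quotient.
\item If $J=x^{-1}(a\OO)$ for a point $x:P\to\OO$, then after enlarging $\OO$ there is a vector in $\mathcal S(U_0(Q),\chi)/a$, non-zero modulo $\vp$, on which $t$ acts by $\tr\rho'$.
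\end{enumerate}
\end{prop}
\begin{proof}
We refer to the $x_i$, and to $x$ in case (2), as the marked points. We may enlarge $\OO$ freely; in (1) this is because $\T^{\rm ps}$ is generated by the values of $t$.

\medskip{\sl Step 1: Shrinking the base.}
Let $y_1,\dots,y_d$ generate $\ker x_1$. The rigid generic fibre of $P$ is smooth and connected \cite[Theorem 2.3.1]{Con}. So for $\delta$ close to $1$, the marked points lie in one connected component of the locus $\max|y_i|<\delta$. This component is geometrically connected, since it has a rational point. Enlarge $\OO$ so that $|\vp|\ge\delta$.

The ring $P[[y_1',\dots,y_d']]/(y_i-\vp y_i')$ has regular generic fibre, and one of its irreducible components contains all the marked points. Let $\Lambda$ be the corresponding domain. Then $\m_P\subset\vp\Lambda$, so the $r_v$ are continuous for the $\vp$-adic topology of $\Lambda$. The map $P\to\Lambda$ is injective, as $P[1/l]$ and $\Lambda[1/l]$ have the same completion at $x_1$. Put $I=I_0\Lambda$.

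\medskip{\sl Step 2: An approximate family with large image.}
The $P$-span of $\rho_0(\ker\eps)$ contains $\vp^{c_0}M_2(P/I_0)$ for some $c_0$. Let $f_1,\dots,f_s$ generate $I_0$, and put $c=(s+1)c_0$. The Lie algebra of $\rho_0(G_F)$ is reductive, and the trace does not vanish on it. Its centre is therefore non-zero, and consists of scalars. So there is $g_0\in G_F$ with $\rho_0(g_0)\in\OO^\times$ and $\eps(g_0)\ne1$.

Choose $M$ such that $2\vp^c(\eps(g_0)-1)$ divides $\vp^{M-1}$. Choose $m_0$ such that $l^2\vp^M\mid\vp^{m_0}$ and $P\cap\m_\Lambda^{m_0}\subset J$; this is possible because $P$ is compact. Put $\nu=l^M\,\#\GL_2(k)$. It kills the image of any representation over $\Lambda/\vp^M$ which is defined over $P$.

We add $2s+1$ places to $S$, each with an unramified lift of $\rho_0$ to $P$. For the first we take $\sigma_w$ close to $g_0$, and a lift which is scalar modulo $\m_P^M$. For the others we take $\sigma_w$ close to $1$, with $q_w\in\eps(G_F)^\nu$, and lifts sending $\sigma_w$ to $1+f_ie$ and to $1+f_ie'$ modulo $\m_P^M$. Lemma \ref{tower} gives a tower $L$, split at these places, and a lift of $\rho_0$ to $P/\m_P^{m_0+M}I_0$. Let $\rho'$ be its reduction modulo $J$, and let $\rho$ be its image over $\Lambda/\vp^{m_0+M}I$.

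Let $\mathcal A\subset M_2(\Lambda/\vp^M)$ be the $\Lambda$-span of $\rho(\ker\eps)$. It is an algebra. It contains conjugates of $f_ie$ and $f_ie'$ by matrices trivial modulo $\vp$, so it contains $f_i^2M_2$, and hence $I^{s+1}M_2$. Iterating the inclusion $\vp^{c_0}M_2\subset\mathcal A+IM_2$, we obtain $\vp^cM_2\subset\mathcal A$.

\medskip{\sl Step 3: Taylor--Wiles primes.}
Put $W=\g\otimes I/\vp^MI$, and write $g^0=2g-\tr g$ for a matrix $g$. All cocycles $G_{L,S}\to W^*$ factor through one finite quotient, through which we may suppose that $\rho\bmod\vp^M$ also factors. Choose $\gamma_1,\dots,\gamma_h\in\ker\eps\subset G_{L,S}$ representing the image of $\ker\eps$ in this quotient. By strong irreducibility we may arrange that every $\rho_i(\gamma_b)$ has distinct eigenvalues. For each $N$, choose a set $Q_N$ of $h$ places outside $S$ with $q_v\equiv1\pmod{l^{N+M}}$, whose Frobenius elements tend to the $\gamma_b$ as $N\to\infty$.

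For $v\in S$ take $\mathcal C_v$ to consist of one lift of $\rho|_{G_v}$ conjugate to $r_v$, and $Z_v=0$. For $v\in Q_N$ let $\mathcal C_v$ consist of the representations
\[\sigma_v\mapsto g,\qquad\tau_v\mapsto\exp(yg^0),\]
where $g\equiv\rho(\sigma_v)\pmod{\vp^{m_0}I}$, $\det g=q_v$ and $y\in\vp^{m_0}I$. Let $Z_v$ consist of the cocycles with $z(\tau_v)\in I\rho(\sigma_v)^0$. These are local conditions.

Let $\phi$ be a cocycle in the dual Selmer group, with $N$ large. It is unramified at $Q_N$, and $\phi(\gamma)$ kills $I\rho(\gamma)^0$ for every $\gamma\in\ker\eps$. Let $H=\ker\eps\cap\ker(\rho\bmod\vp^M)$. Comparing $\gamma$ with $\eta\gamma$ for $\eta\in H$, we find that $\phi(\eta)$ kills $Ig^0$ for all $g\in\mathcal A$. So $2\vp^c\phi$ is inflated from $G_{L,S}/H$. The Frobenius at the first auxiliary place is central in this group, and acts on $W^*$ by $\eps(g_0)$. Hence $\vp^{M-1}$ kills the class of $\phi$.

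Lemma \ref{newton} now gives lifts $\rho^{(N)}:G_{L,S\cup Q_N}\to\GL_2(\Lambda/\vp^NI)$ of $\rho\bmod\vp^{m_0}I$. Pass to a subsequence along which the $h$ pairs $(g,y)$ converge $\m_\Lambda$-adically, to pairs $(g_b,y_b)$. Let $\Lambda'$ be a domain obtained by adjoining to $\Lambda$ an eigenvalue $\alpha_b$ of each $g_b$, and write $\m$ for its maximal ideal. After enlarging $\OO$, the marked points extend to maps $\Lambda'\to\OO$.

For each $j$ choose $N$ large compared with $j$, and put $Q=Q_N$ and $B=\Lambda'/\m^j$. At the $b$-th place $v$ of $Q$, define a character $\mu_v:G_v\to B^\times$ by
\[\mu_v(\sigma_v)=\alpha_b,\qquad\mu_v(\tau_v)=\exp\bigl(y_b(\alpha_b-\alpha_b^{-1})\bigr).\]
Then $\tr\rho^{(N)}|_{G_v}=\mu_v+\eps\mu_v^{-1}$ in $B$. The restrictions of the $\mu_v$ to inertia make $B$ an $\OO[\Delta]$-algebra.

\medskip{\sl Step 4: A bound on a cotangent space.}
Let $\mathcal M$ be the localisation of $\mathcal S(U_j(Q),\chi)$ at the maximal ideal of $\T(U_j(Q),\chi)$ defined by $\pi_L$. For the second assertion of (1), replace $\mathcal M$ by its ordinary part. It is free over $\OO[\Delta]$. Replace $\T'$ by its quotient acting on $\mathcal M$.

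Let $R$ be the $B$-subalgebra of $(\T'\otimes_{\OO[\Delta]}B)\times B$ generated by the values of $(t,\tr\rho^{(N)})$ and of the $(\xi_v,\mu_v)$. Let $\lambda:R\to B$ be the second projection, with kernel $\mathfrak P$. We claim that $\mathfrak P\otimes_{R,x_1\lambda}\OO/\vp^j$ has length bounded independently of $j$.

The pseudorepresentation $(t,\tr\rho^{(N)})$ factors through the largest quotient of $G_{L,S\cup Q}$ in which $\ker\rb_1^{\rm ss}$ becomes pro-$l$. This group has a bounded number of generators, because $\#Q=h$. By the trace identities for $2\times2$ matrices, the $B$-algebra $R$ has a bounded number of generators. It therefore suffices to bound the orders of the $B$-derivations $\partial:R\to(E/\OO)[\vp^j]$.

Let $\partial$ be one, and put $\delta(g)=\partial(t(g),\tr\rho^{(N)}(g))$. Since $x_1(\alpha_b-\alpha_b^{-1})\ne0$, it suffices to bound the order of $\delta$. The function $\tr\rho_1+\delta$ is a pseudorepresentation over $\OO\oplus E/\OO$. By \cite[Proposition 2.7]{NT} there is $k_0$, depending only on $\rho_1(G_L)$, such that $l^{k_0}\delta=\tr(z\rho_1)$ for a cocycle $z$ valued in $M_2(E/\OO)$.

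For $v\in Q$, the element $(\xi_v,\mu_v)(\tau_v)$ lies in $B$ and is sent to $1$ by $x_1$. So $\delta(\tau_v)=0$ and $\delta(\tau_v\sigma_v)=\delta(\sigma_v)$. Hence $Y=z(\tau_v)$ satisfies
\[\tr Y=\tr Y\rho_1(\sigma_v)=0,\qquad\rho_1(\sigma_v)Y\rho_1(\sigma_v)^{-1}=q_vY.\]
As $N\to\infty$, these linear equations converge to a system with no non-zero solution in $M_2(E)$. So $Y$ has bounded order, and a bounded multiple of $\delta$ factors through $G_{L,S}$.

We treat the places $v\mid l$ in the manner of \cite{WWE}. Choose a finite extension of $L_v$ over which $r_v$, and the Galois representations of all forms with a $(U_v,\chi_v)$-vector, become semistable. Let $\mathfrak J_v\subset\OO[[G_v]]$ be the common annihilator of the representations which become semistable over it, with Hodge--Tate weights among those of $\eps\oplus1$. By Liu's theorem \cite{Liu} that a limit of torsion semistable representations of bounded weights is semistable, every $E$-representation killed by $\mathfrak J_v$ is de Rham. Our $\delta$ vanishes on $g\mathfrak J_v$ for all $g\in G_L$.

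Let $\mathcal D$ be the module of all $E/\OO$-valued deformations $\delta$ of $\tr\rho_1$ on $G_{L,S}$, with fixed determinant, which have this vanishing property. It is cofinitely generated, and independent of $j$. If it were infinite, there would be a non-zero such deformation valued in $\OO$. This would be the trace of a non-trivial first order deformation of $\rho_1[1/l]$, which is killed by the $\mathfrak J_v$ because $\rho_1$ is absolutely irreducible. As the local components of $\pi_L$ are generic, it would give a non-zero element of $H^1_g(L,\ad\rho_1)=H^1_f(L,\ad\rho_1)$. But this group vanishes for every non-CM Hilbert eigenform \cite[Theorem B]{NT}. So $\mathcal D$ is finite, and the claim follows.

\medskip{\sl Step 5: An eigenform over $B$.}
The Fitting ideal of the $R$-module $\mathfrak P$ annihilates it, and its formation commutes with base change. So there is $u\in R$ with $u\mathfrak P=0$ such that $x_1\lambda(u)$ has bounded valuation.

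Choose a primitive vector $f\in\mathcal M_\Delta$ belonging to $\pi_L$, on which each $\xi_v(\sigma_v)$ acts by the eigenvalue of $\rho_1(\sigma_v)$ close to $x_1(\alpha_b)$. Lift $f\bmod\vp^j$ to a vector $\tilde f$ in the free $B$-module $\mathcal M\otimes_{\OO[\Delta]}B$, and put $f_j=u\tilde f$. Then $R$ acts on $f_j$ through $\lambda$, and $f_j$ specialises at $x_1$ to $x_1\lambda(u)f$. Let $\mathfrak c_j\supset\m^j$ be the ideal of $\Lambda'$ generated by the coordinates of $f_j$. Then $x_1(\mathfrak c_j)$ contains a fixed power of $\vp$.

\medskip{\sl Step 6: Conclusion.}
Let $\Phi$ be a polynomial over $\OO$ in the $t(g)$ which vanishes in $\T^{\rm ps}$, or in its ordinary quotient in the ordinary case. Then $\theta\Phi$ kills $\mathcal M$, so $\lambda(\Phi)\lambda(\theta)\mathfrak c_j\subset\m^j$. Now $\lambda(\theta)$ tends to $\prod_b(\alpha_b-\alpha_b^{-1})^2$, which is non-zero at $x_1$. So $\lambda(\theta)\mathfrak c_j$ contains an element outside a fixed power of $\m$. As $\Lambda'$ is a compact domain, $\lambda(\Phi)$ tends to $0$ as $j\to\infty$, uniformly in $\Phi$. For large $j$ we thus have $\Phi(\tr\rho^{(N)})\in\m_\Lambda^{m_0}$, and so $\Phi(\tr\rho')=0$ in $P/J$. This proves (1).

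Pass to a subsequence along which the $\mathfrak c_j$ converge, modulo each power of $\m$, to an ideal $\mathfrak c\ne0$. Let $x$ be a marked point and let $0\ne a\in\vp\OO$. As $\Lambda'$ is a domain, there is a surjection $\mathfrak c\to\OO$ which is linear over $x$. By the Artin--Rees lemma, its reduction modulo $a$ kills $\mathfrak c\cap\m^i$ for some $i$. For large $j$ it therefore induces a surjection $\mathfrak c_j/\m^j\to\OO/a$. Applying this to the coordinates of $f_j$, we obtain an eigenvector in $\mathcal M\otimes_{\OO[\Delta],x}\OO/a$ which is non-zero modulo $\vp$. In case (2) we have $a\mid\vp^{m_0}$, so $\Delta$ acts trivially on $\OO/a$. This proves (2).

Finally we prove that $\rho_i$ is modular. We may assume that $[F:\Q]$ is even. Take $D$ split at all finite places, $\chi=1$, and $U$ small at $S$. Since $x_i(I)=0$, the previous paragraph gives, for every $a$, a primitive eigenvector in $\mathcal S(U_0(Q),1)/a$ with eigenvalues $\tr\rho_i$. Suppose that $\rho_i|_{G_L}$ does not occur in $\mathcal S(U,1)$. Choose a polynomial $\Phi$ in the $t(g)$ which kills $\mathcal S(U,1)$ and does not vanish at $\tr\rho_i$. Then $\theta\Phi$ kills $\mathcal S(U_0(Q),1)$, while its value at $\tr\rho_i$ has bounded valuation. This is a contradiction for $a$ small enough. So $\rho_i|_{G_L}$ is modular, and hence so is $\rho_i$.
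\end{proof}

\begin{cor}\label{match}
Let $\pi$ be a non-CM form. Let $\rho:G_F\to\GL_2(\OO)$ be finitely ramified and strongly irreducible, of determinant $\eps$ and weight two. Suppose that $\rb^{\rm ss}\cong\rb_\pi^{\rm ss}$, and that $\rho$ and $\rho_\pi$ have the same kind at every finite place. Then $\rho$ is modular.
\end{cor}
\begin{proof}
After enlarging $\OO$, choose lattices with the same semisimple reduction. After a solvable base change, at each $v\in S$ both representations are points of one of the rings $R_v$ of (R2). Let $P=(\widehat\bigotimes_{v\in S}R_v)[[s]]$. The two representations, together with $s\mapsto(0,\vp)$, define a surjection $P\to\OO\times_k\OO$. Apply Proposition \ref{cont} with $I_0$ its kernel.
\end{proof}

\section{Changing the local behaviour of a form.}\label{sec:seeds}
\subsection{Standard congruences}
Two forms are \emph{congruent} if their residual representations have the same semisimplification. The two lemmas of this subsection are variants of arguments in \cite{SW}, \cite{Tay} and \cite[\S3]{Kff}.

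For $v\mid l$, let $\mathfrak I$ be the Iwahori order in $M_2(F_v)$, and let $\Pi$ be the standard antidiagonal generator of its radical. For odd $m$, put $U_v^m=F_v^\times(1+\Pi^m\mathfrak I)$. Applying an additive character of level one to $\tr(\Pi^{-m}x)$ gives a character $\chi_v^m(1+x)$ of order $l$, which we extend trivially to the centre. Every irreducible representation containing $\chi_v^m$ is supercuspidal, with conductor exponent $m+2$. Conversely, a representation with trivial central character and conductor exponent $3$ contains a character of $U_v^1$ of order $l$. See \cite[\S\S12--15, 25]{BH}.

\begin{lem}\label{types}
Let $\pi$ be a form. Let $\Sigma$ be a set of finite places at which $\rho_\pi$ is special, and $\Sigma'$ a disjoint set of places above $l$ at which it is ordinary. Then over some solvable extension there is a congruent form $\pi'$ which is special above $\Sigma$ and unramified at all other finite places. Among the other places above $l$, it is ordinary exactly at those above $\Sigma'$.

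We may take $\pi'$ to be non-CM if $\Sigma\ne\emptyset$, or if $\tr\rho_\pi([g^2,h^2])\not\equiv2\pmod{\zeta_{l^2}-1}$ for some $g,h\in G_F$.
\end{lem}
\begin{proof}
Let $T$ be a non-empty finite set of places, outside $\Sigma$ and prime to $l$, containing all such places at which $\pi$ ramifies. Make a base change which preserves the image of $\rho_\pi$ modulo $l$ and the bound on the $l$-power orders in the stabilisers. We may then assume that $\pi$ has Iwahori fixed vectors everywhere, that $[F:\Q]$ and $\#\Sigma$ are even, and that $q_v-1$ is highly divisible by $l$ for $v\in T$.

Let $D$ be ramified at $\Sigma$ and $\infty$, and define $(U,\chi)$ as follows, writing matrices as $\mat abcd$.
\begin{itemize}
\item For $v\in T$, take Iwahori level and a character of $a/d$ of order $l^2$.
\item For $v\in\Sigma'$, take the centre times the integral matrices with $a\equiv d\pmod{v^m}$ and $c\equiv0\pmod{v^{m'}}$, where $m'\gg m\gg0$. Take a character of $a/d$ of order $l^2$.
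\item For the remaining $v\mid l$ outside $\Sigma$, take $(U_v^m,\chi_v^m)$ with $m$ large.
\end{itemize}
In the last two cases $U_v/F_v^\times$ is torsion free. So in all cases $\chi$ is trivial on the stabilisers.

The form $\pi$ gives a primitive eigenvector in $\mathcal S(U,1)$ on which the operators $\mathbf U_v$, for $v\in\Sigma'$, act by units. By \eqref{cong} it gives such an eigenvector in $\mathcal S(U,\chi)/(\zeta_{l^2}-1)$. Let $\pi'$ occur in the corresponding localisation of $\mathcal S(U,\chi)$. It is infinite-dimensional, and principal series at $T\cup\Sigma'$, because $\chi_v^2\ne1$ at these places. It is ordinary at $\Sigma'$, special at $\Sigma$, and supercuspidal at the remaining places above $l$. A further base change removes its ramification outside $\Sigma$.

A CM form is nowhere special, and satisfies $t([g^2,h^2])=2$. This gives the last assertion.
\end{proof}

\begin{lem}\label{raise}
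Let $\pi$ be a form with $\rb_\pi$ irreducible, and let $\Sigma$ be a finite set of finite places prime to $l$. Then over some solvable extension there is a congruent form which is special above $\Sigma$.
\end{lem}
\begin{proof}
We keep $\rb_\pi$ irreducible throughout. We may assume that at each place of $\Sigma$, the representations $\rb_\pi$ and $\omega$ are trivial and $\pi$ is unramified or special. Make a quadratic base change, split at the special places of $\Sigma$ and inert at the others. Let $D$ be ramified at the former and at $\infty$, and take $U$ small at an auxiliary place.

Let $v\in\Sigma$ be unramified for $\pi$. After localising at the maximal ideal of $\pi$, the degeneracy map $\mathcal S(U,1)^2\to\mathcal S(U_0(v),1)$ is injective modulo $\vp$, by strong approximation. Its composite with its adjoint has determinant $(1+q_v)^2-T_v^2$, which is not a unit. So the map is not surjective, and some congruent form on $D$ is special at $v$. We conclude by induction on the number of unramified places of $\Sigma$.
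\end{proof}

\subsection{Special components above $l$}
\begin{prop}\label{special}
Let $\rb:G_F\to\GL_2(k)$ be odd, and modular or reducible. Let $\Sigma$ be a finite set of finite places prime to $l$. Then over some solvable extension, $\rb^{\rm ss}$ comes from a form which is special at all places above $\Sigma$ and $l$.
\end{prop}
\begin{proof}
We may assume that $\det\rb=\omega$.

\medskip{\sl Step 1: The reducible case.}
Suppose that $\rb$ becomes reducible over some solvable extension. After a base change and a quadratic twist, we may assume that $\rb^{\rm ss}=\omega\oplus1$, and that there is a totally definite $D$ whose finite ramified places are those above $\Sigma$ and $l$. The constant function has $t=\eps+1$. Apply \eqref{cong} with a character of order $l^2$ at one auxiliary place, as in the proof of Lemma \ref{types}. The resulting automorphic representation is infinite-dimensional, and gives the required form.

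From now on $\rb$ is irreducible over every solvable extension. A modular residual representation is modular of parallel weight two, so we may assume that $\rb$ comes from a form. We may also assume that $[F:\Q]$ and $\#\Sigma$ are even, that $\rb$ is unramified at all finite places, and that $\rb$ and $\omega$ are trivial at the places of $\Sigma$ and above $l$.

\medskip{\sl Step 2: A local family.}
By Hilbert irreducibility and weak approximation there is an elliptic curve over $F$ whose mod $3$ and mod $l$ images contain $\SL_2$, and which at each $v\mid l$ is a Tate curve whose parameter is a uniformiser. It is modular, since its mod $3$ representation is absolutely irreducible over $F(\zeta_3)$ \cite[Theorem 3]{FLS}. Apply \eqref{cong} to it, with the characters $\chi_v^1$ and with small level at an auxiliary place. We obtain potentially Barsotti--Tate representations
\[r_v=\mat abcd:G_v\to\GL_2(\OO),\qquad r_v\equiv\mat1{\kappa_v}01\pmod\vp,\]
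of determinant $\eps$ and conductor exponent $3$. Here $\kappa_v$ is the Kummer character of a uniformiser.

The representation $\mat a{sb}{s'c/\vp}d$ over the domain $\OO[[s,s']]/(ss'-\vp)$ lifts the trivial representation. All its specialisations are conjugate to $r_v$ over $\overline\Q_l$. So they lie on one component $R_v$ of a ring as in (R1). Note that $s$ may be given arbitrarily small positive valuation.

Let $e_v$ be the absolute ramification index of $F_v$. The character $\kappa_v$ is non-trivial on the upper ramification group of index $le_v/(l-1)$. Choose $g_v$ in that group with $\kappa_v(g_v)\ne0$. Fontaine \cite{Fon} proved that over a field of absolute ramification index $e$, the groups of index greater than $le/(l-1)-1$ act trivially on every finite flat group scheme killed by $l$. A tame extension multiplies the upper numbering by its ramification index. So $g_v$ acts trivially modulo $l$ on every lattice which becomes Barsotti--Tate over a tame extension.

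\medskip{\sl Step 3: A form on these components.}
By Theorem \ref{lift}, over an extension split at $\Sigma$ and $l$, there is a strongly irreducible lift $\rho_1$ of $\rb$, of determinant $\eps$, which is special above $\Sigma$ and lies on the $R_v$ above $l$. It is non-ordinary above $l$, and special somewhere. By Lemmas \ref{raise} and \ref{types}, over a further solvable extension $\rb$ comes from a non-CM form with the same kinds as $\rho_1$. So $\rho_1$ is modular, by Corollary \ref{match}. Replace $F$ by the field over which $\rho_1=\rho_\pi$ is defined, and let $d$ be the number of its places above $l$.

\medskip{\sl Step 4: Moving along the family.}
Let $P=\widehat\bigotimes_{v\mid l}R_v$, and let $I_0$ be the ideal of the point $\rho_1$. At the other places of $S$ we use constant local lifts. Let $x$ be a point at which all the parameters $s$ have one value, with $s^d\notin(\zeta_l-1)$. We apply Proposition \ref{cont}(2) with $a=\zeta_l-1$, taking $L$ inert above $l$ and split at $\Sigma$. Thus $L$ still has $d$ places above $l$, and $\pi_L$ has conductor exponent $3$ at each of them.

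Take $D$ ramified at $\Sigma$ and $\infty$. For $v\mid l$ take $U_v=U_v^1$, with a character of order $l$ contained in $\pi_L$. Take $U$ small at the other finite places of $S\setminus\Sigma$, and include one such place so that the stabilisers are trivial. Let $\T$ be the localisation of $\T(U_0(Q),1)$ at the maximal ideal of $\rb$. By \eqref{cong} we get a homomorphism $\T\to\OO/(\zeta_l-1)$ sending $t$ to $\tr\rho'$. As $\rb$ is irreducible, $t$ is the trace of a representation $\rho_\T$ over $\T$, which is sent to a conjugate of $\rho'$. Let $J_v\subset\T$ be generated by the entries of $\rho_\T(g_v)-1$. Its image contains $s$, so $\prod_{v\mid l}J_v\not\subset l\T$.

At each $v\mid l$, the forms occurring in $\T$ are special or tamely ramified principal series. Let $\T/\mathfrak a_v$ be the quotient acting on the latter. Step 2, applied to the lattice $(\T/\mathfrak a_v)^2$, gives $J_v\subset\mathfrak a_v+l\T$. If no form were special at every $v\mid l$, we would have $\prod\mathfrak a_v=0$, and so $\prod J_v\subset l\T$. This contradiction completes the proof.
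\end{proof}

\begin{cor}\label{modular}
Let $\rho:G_F\to\GL_2(\OO)$ be odd, finitely ramified, strongly irreducible, of weight two, and special at some place. If $\rb$ is modular or reducible, then $\rho$ is modular.
\end{cor}
\begin{proof}
We may assume that $\det\rho=\eps$. By Proposition \ref{special} and Lemma \ref{types}, over a solvable extension $\rb^{\rm ss}$ comes from a non-CM form with the same kinds as $\rho$. Apply Corollary \ref{match}.
\end{proof}

\section{Main results.}\label{sec:main}
\subsection{}
Throughout, $l$ is any prime and $F$ is any totally real field. A representation over an order is \emph{ordinary modular} if each of its specialisations comes from a cuspidal Hilbert eigenform of parallel weight two which is ordinary at all places above $l$.

\begin{thm}\label{strong}
Let $B$ be a finite quotient of an order $A$. Let $\rho:G_F\to\GL_2(B)$ be odd, with $\rb$ modular or reducible. If $l=2$, assume that $\rho|_{G_v}$ has an odd lift to $A$ for each $v\mid\infty$. Then there is a solvable extension $L/F$ such that $\rho|_{G_L}$ has an ordinary modular lift $G_L\to\GL_2(A)$, of determinant $\eps$ and level prime to $l$.
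\end{thm}
\begin{proof}
The character $\eps^{-1}\det\rho$ is totally even. So after a base change we may assume that $\det\rho=\eps$, and that $\rho$ is unramified at all finite places and trivial at those above $l$. Take $r_v=\eps\oplus1$ for $v\mid l$, and odd lifts for $v\mid\infty$. Now apply Theorem \ref{lift} and Corollary \ref{modular}.
\end{proof}

\begin{cor}
Let $f$ be a cuspidal Hilbert eigenform of any regular algebraic weight and any level, whose Galois representation is defined over $\OO$, and let $n\ge1$. Then over some solvable extension $L$ there is an ordinary newform $g$, of parallel weight two and level prime to $l$, with $a_w(g)\in\OO$ and $a_w(g)\equiv a_w(f_L)\pmod{\vp^n}$ for all but finitely many $w$.
\end{cor}
\begin{proof}
Take $A=\OO$ and $\rho=\rho_f\bmod\vp^n$.
\end{proof}

Let $\T^{\rm ord}_L$ be the $\Z_l$-algebra generated by the $T_w$, for $w\nmid l$, acting on the cusp forms over $L$ of parallel weight two, level one and trivial central character which are ordinary at all places above $l$. The next theorem extends \cite[Proposition 6.1.3]{BLGG} from fields to all finite local rings, and removes its hypotheses on $l$ and on the image.

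\begin{thm}\label{levelone}
Let $B$ be a finite local $\Z_l$-algebra. Let $\rho:G_F\to\GL_2(B)$ be odd, with $\rb$ modular or reducible. Then there are a solvable extension $L/F$, over which $\rho$ is unramified at all finite places, and a homomorphism $\T^{\rm ord}_L\to B$ sending $T_w$ to $\tr\rho(\sigma_w)$ for all $w\nmid l$.
\end{thm}
\begin{proof}
We may replace $B$ by a larger finite local ring. In particular we may assume that $B$ is an $\OO$-algebra with residue field $k$, for $\OO$ as large as we like. We may also assume that $\rb$ is semisimple. Indeed, if $\rb$ is upper triangular, conjugation by $\diag(s,1)$ gives a representation over $B[s,s^{-1}\m_B]/(s^h)$ with the same trace and diagonal reduction, and this ring contains $B$ for large $h$. As before, we may assume that $\det\rho=\eps$, and that $\rho$ is unramified at all finite places and trivial above $l$.

By Theorem \ref{lift} and Corollary \ref{modular}, over a solvable extension $\rb$ has an ordinary modular lift to $\OO$ whose image contains $\Gamma(1)$. Put $g=\diag(1+\vp,(1+\vp)^{-1})$ and $h=(1+\vp e)(1+\vp e')$. Then
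\[\tr[g^2,h^2]-2=-\bigl((1+\vp)^2-(1+\vp)^{-2}\bigr)^2\,\vp^2(2+\vp^2)^2 .\]
This is not divisible by $\zeta_{l^2}-1$ if $E$ is sufficiently ramified. Apply Lemma \ref{types} with $\Sigma=\emptyset$ and $\Sigma'$ the set of all places above $l$. We may thus assume that $[F:\Q]$ is even, and that $\rb$ is the reduction of a lattice in $\rho_\pi$, where $\pi$ is an ordinary non-CM form of level one.

Let $S$ consist of the places above $l$ and $\infty$, and let $R_v$ be the ordinary Barsotti--Tate ring or the odd ring of (R2). Both $\rho_\pi$ and $\rho$ define points of each $R_v$; for $v\mid l$ this is because $\rho|_{G_v}$ is the reduction of $\eps\oplus1$. Extend the resulting map $\widehat\bigotimes R_v\to\OO\times_kB$ to a surjection from a power series ring $P$ over $\widehat\bigotimes R_v$, with kernel $I_0$.

Apply Proposition \ref{cont}(1) with $\rho_0=(\rho_\pi,\rho)$ and $J=\ker(P\to B)$, taking $D$ split and $U$ maximal at all finite places. We find that $\tr\rho$ factors through the Hecke algebra of a finite set of ordinary forms, which are principal series at every finite place. Over a further solvable extension $L$ they all have level one. Base change maps $\T_L^{\rm ord}$ to their Hecke algebra, and hence to $B$.
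\end{proof}

\begin{thm}\label{overF}
Let $B$ be a finite quotient of an order $A$, and let $\psi:G_F\to A^\times$ be totally odd with $\psi/\eps$ of finite order. Let $\rho:G_F\to\GL_2(B)$ have determinant $\psi$. Suppose that $\rb$ satisfies \textup{(H)} and is modular or reducible. Then the following are equivalent.
\begin{enumerate}
\item The representation $\rho$ has an ordinary modular lift $G_F\to\GL_2(A)$ of determinant $\psi$.
\item For each finite $v$, the representation $\rho|_{G_v}$ has a lift to $A$ of determinant $\psi$, whose specialisations are ordinary of weight two if $v\mid l$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2). Lifts at the infinite places exist because $l$ is odd. So the converse follows from Theorem \ref{lift} and Corollary \ref{modular}.
\end{proof}

The same proofs give modular lifts of any prescribed kinds at the places above $l$.

\subsection{Base change cannot always be avoided}
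\begin{prop}\label{counter}
For every prime $l$ there are $F$, $\OO$, $\psi$, and a representation $\rho:G_F\to\GL_2(\OO/\vp^2)$ with $\rb$ irreducible and modular, such that the following hold. The representation $\rho$ satisfies condition \textup{(2)} of Theorem \ref{overF} for $A=\OO$, and has odd lifts at the infinite places. It has no modular lift to $\GL_2(\overline\Z_l)$ of any weight or level.
\end{prop}
\begin{proof}
Let $k_0=\F_{l^2}$, and let $k=k_0(\lambda)$ have degree $5$ over $k_0$. Put $\OO=W(k)[\zeta_l]$ and $\vp=\zeta_l-1$. We take $F\supset\Q(\zeta_{l^3})^+$ and $K=F(\zeta_{l^3})$, and fix a complex conjugation $c$.

\medskip{\sl Step 1: Two candidates.}
Choose a character $\vartheta$ of $G_K$ such that $\vartheta$ and $\chi=\vartheta/\vartheta^c$ have order $l+1$. Then $\rb=\Ind\overline\vartheta$ is irreducible, and comes from a CM form. The matrices $\mat0b{b^l}0$ with $b\in k_0$ form an irreducible $\F_l[G_F]$-submodule of $\ad\rb$. Choose cocycles $a_1,a_2$ valued in it, each ramified at a place where $\rb$ and the other are not. On $G_K$ their upper right entries are cocycles $b_i\in Z^1(G_K,k_0(\chi))$, and $(b_1,b_2)$ maps $\ker\chi$ onto $k_0^2$.

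After a linearly disjoint solvable base change, we may assume that the places above $l$ split in $K$. We may also assume that $\vartheta$, $b_1$ and $b_2$ are unramified everywhere and trivial at the places above $l$. The class of $b_1\cup b_2^l$ in $H^2(K,k_0)$ is then locally trivial, so $b_1\cup b_2^l=du$ for a cochain $u$. Let $T$ be a finite $c$-stable set of places, containing those above $l$, outside which $u$ is unramified.

For $g,h\in\ker\chi$ we have $u([g,h])=b_1(h)b_2(g)^l-b_1(g)b_2(h)^l$ and $b_i(cgc)=b_i(g)^l$. So some such commutator $\gamma$ satisfies $u(\gamma)+u(c\gamma c)\ne0$. Choose a prime $\mathfrak p\notin T$ of $K$, split over $F$, with Frobenius close to $\gamma$. As $\gamma$ is trivial in every ray class group, we may assume that $\mathfrak p$ has a generator $p$ which is a local $l$-th power at each place of $T$. Let $\eta=\zeta_l^\xi$ be its Kummer character. Then $\nu=\xi-\xi^c$ is the Kummer class of $pp^c$. Consider the two representations
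\[(1+\vp(\lambda a_1+\lambda^2a_2))\Ind\vartheta,\qquad(1+\vp(\lambda a_1+\lambda^2a_2))\Ind(\vartheta\eta)\]
over $\OO/\vp^2$. Modulo $\vp^2$, the character $\eps$ is the quadratic character of $K/F$, so each determinant has a lift $\psi$ of the required form. Both representations are trivial above $l$, diagonal at $\mathfrak p$, unramified at the other finite places, and conjugate to $\mat0110$ at infinity. So both have all the required local lifts. Suppose that both have modular lifts. We derive a contradiction.

\medskip{\sl Step 2: Where a lift can ramify.}
Let $w\nmid l\mathfrak p\mathfrak p^c$ be a place of $K$ at which one of the lifts ramifies. We claim that $b_2|_{G_w}=0$. The group $1+\vp^2M_2(\overline\Z_l)$ is torsion free, so the lift is special at $w$. Its determinant is a finite order character times a power of $\eps$, and $q_w\equiv1\pmod{l^3}$. So both Frobenius eigenvalues are congruent modulo $\vp^2$ to one root of unity.

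It follows that $\chi(\sigma_w)=1$, and that $\sigma_w$ acts by $\vartheta(\sigma_w)(1+\vp X)$, where the reduction of $X$ has an eigenvalue in $\F_l$. Its diagonal entries also lie in $\F_l$. Hence
\[(\lambda b_1+\lambda^2b_2)(\lambda b_1^l+\lambda^2b_2^l)(\sigma_w)\in\F_l .\]
As $\lambda$ has degree $5$, we get $b_2(\sigma_w)=0$, which proves the claim.

\medskip{\sl Step 3: Reciprocity.}
On $G_K$, write either lift as $\mat*{\vp\beta d}*d$. Modulo $\vp^2$, the function $\beta$ is a cocycle for $\chi$ in the first case and for $\chi(1+\vp\nu)$ in the second. In both cases it reduces to $\lambda b_1+\lambda^2b_2$ modulo $\vp$.Subtract the two cocycles, divide by $\vp$, reduce modulo the maximal ideal, and apply a suitable $k_0$-linear map $\overline\F_l\to k_0$. We obtain a cochain $y$ with $dy=\nu\cup b_1$, which is unramified wherever both lifts are. Thus $y\cup b_2^l+\nu\cup u$ is a $2$-cocycle valued in $k_0$.

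At any finite place $w\ne\mathfrak p,\mathfrak p^c$, each of its two terms either vanishes or is inflated from the unramified quotient of $G_w$, by Step 2 and the choice of $p$. So the local invariant at $w$ is zero. At $\mathfrak p$ and $\mathfrak p^c$ we have $b_2=0$, and the two invariants add up to $\pm(u(\gamma)+u(c\gamma c))\ne0$. This contradicts the reciprocity law, so one of our two representations has no modular lift.
\end{proof}

\end{document}
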